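\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[Hausdorff measures of restricted projections]{Sharp Hausdorff measure estimates for restricted families of projections in $\mathbb{R}^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
Let $\pi_\theta$ be the orthogonal projections of $\R^3$ onto the planes $\gamma(\theta)^\perp$, where $\gamma$ is a non-degenerate $C^2$ curve. These projections are known to preserve every Hausdorff dimension $s\le 2$ almost surely. For each $s\in(0,2]$, we determine the exact loss on the level of Hausdorff measures. Given gauges $\varphi\lesssim r^s\lesssim\psi$ with natural monotonicity properties, $\cH^\varphi(B)>0$ forces $\cH^\psi(\pi_\theta(B))>0$ for almost every $\theta$ if and only if $\int_0^1(\varphi/\psi)^{1/s}\,dr/r<\infty$. For $s<2$, we also show that there is no loss at all at a single scale, or for packing measure.
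\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of the size of a set in $\R^3$ survives projection along a one-parameter family of directions? When all directions are allowed, the theorems of Marstrand \cite{Mar}, Kaufman \cite{Ka} and Mattila (see \cite[Chapter 9]{Mat}) show that Hausdorff dimension, and even positivity of capacity, is almost surely preserved up to the dimension of the target. The restricted families considered here were introduced by K. F\"assler and T. Orponen \cite{FO}.

\begin{definition}[Non-degenerate families]
Let $J\subset\R$ be an open interval. A $C^2$ curve $\gamma\colon J\to S^2$ is \emph{non-degenerate} if $\det(\gamma,\gamma',\gamma'')$ has no zeros. For such a curve, $\pi_\theta$ denotes the orthogonal projection onto $\gamma(\theta)^\perp$.
\end{definition}

For $C^3$ curves, Orponen \cite{Or} proved that if $B\subset\R^3$ is analytic and $\dim B=s>1$, then $\dim\pi_\theta(B)\ge\sigma(s)$ for almost every $\theta$, with some $\sigma(s)>1$. Explicit bounds were given by D. and R. Oberlin \cite{OO}, Orponen and L. Venieri \cite{OV}, and T. Harris \cite{Ha1}. The conjecture of \cite{FO} was then settled by Gan, Guo, Guth, Harris, Maldague and Wang:

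\begin{thm}[\cite{G6}]\label{known}
If $B\subset\R^3$ is a Borel set, then $\dim\pi_\theta(B)=\min\{\dim B,2\}$ for almost every $\theta\in J$. If $\dim B>2$, then $\pi_\theta(B)$ has positive area for almost every $\theta\in J$.
\end{thm}

See \cite{KOV,PYZ,GGM,Ha2} for projections onto lines, and \cite{GGW,JO} for higher dimensions. The proof of Theorem \ref{known} gives up a small power of the scale. If $\cH^s(B)>0$, it therefore only shows that $\cH^{s-\epsilon}(\pi_\theta(B))>0$. For the full family of projections in the plane, much finer statements in terms of gauge functions are due to Peres and Solomyak \cite{PSo} and to Beresnevich, Falconer, Velani and Zafeiropoulos \cite{BFVZ}. We obtain the exact statement for the restricted families.

A \emph{gauge} is a continuous non-decreasing function $\varphi\colon(0,1]\to(0,\infty)$ with $\varphi(0+)=0$. A pair of gauges $(\varphi,\psi)$ is \emph{$s$-admissible} if $\varphi(r)/r^s$ is non-decreasing, while $\varphi(r)/r^3$ and $\psi(r)/r^s$ are non-increasing. The basic examples are, for small $r$,
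\begin{equation}\label{logs}
\varphi(r)=r^s\big(\log\tfrac1r\big)^{-a},\qquad \psi(r)=r^s\big(\log\tfrac1r\big)^{b},\qquad a,b\ge0.
\end{equation}

\begin{thm}\label{main}
Let $\gamma$ be non-degenerate, let $0<s\le2$, and let $(\varphi,\psi)$ be $s$-admissible. The following are equivalent.
\begin{itemize}
\item[(a)] $\displaystyle\int_0^1\Big(\frac{\varphi(r)}{\psi(r)}\Big)^{1/s}\,\frac{dr}{r}<\infty$.
\item[(b)] Every analytic set $B\subset\R^3$ with $\cH^\varphi(B)>0$ satisfies $\cH^\psi(\pi_\theta(B))>0$ for almost every $\theta\in J$.
\end{itemize}
If \emph{(a)} fails, there is a compact set $B$ with $\cH^\varphi(B)>0$ such that $\cH^\psi(\pi_\theta(B))=0$ for every $\theta$ in a non-trivial interval.
\end{thm}

For the gauges \eqref{logs}, the condition is $a+b>s$. In particular, Theorem \ref{main} contains both parts of Theorem \ref{known}. It also shows that the restricted families really differ from the full one. If $1<s\le2$ and $(a,b)=(s,0)$, the set $B$ in the last sentence of the theorem has positive $s$-capacity, yet its projections are $\cH^s$-null for an interval of parameters. So the capacity form of the projection theorem fails throughout the range $1<s\le 2$.

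The logarithmic loss comes from letting the scale vary. Below the critical dimension, nothing is lost at any one scale:

\begin{thm}\label{main2}
Let $1<s<2$, let $I\subset J$ be a compact interval, and let $\delta>0$. Assume that $\mu$ is a finite compactly supported measure on $\R^3$ with $\mu(B(x,r))\le r^s$ for all $x\in\R^3$ and $r\ge\delta$. Then, for $\lambda\ge1$,
\[
\int_I\mu\big(\{x:\mu(\{y:|\pi_\theta(x-y)|\le\delta\})>\lambda\delta^s\}\big)\,d\theta\le C\lambda^{-1/s}\mu(\R^3),
\]
where $C$ depends only on $\gamma$, $I$ and $s$. The exponent $1/s$ cannot be increased.
\end{thm}

\begin{cor}\label{packing}
Let $0<s<2$, and let $B\subset\R^3$ be analytic with $\cH^s(B)>0$. Then $\pi_\theta(B)$ has positive $s$-dimensional packing measure for almost every $\theta\in J$.
\end{cor}

By Theorem \ref{main} with $\varphi=\psi=r^s$, the corollary is false for $s=2$, and it is false for every $s$ with Hausdorff measure in place of packing measure.

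The cases $s\le1$ of Theorem \ref{main} are elementary. For $s>1$ the examples above rule out an energy argument, and decoupling by itself loses a factor $\delta^{-\epsilon}$, which no logarithm can absorb. The main new ingredient is Lemma \ref{planks}, an $L^p(\mu)$ estimate for sums of wave packets. It has no $\epsilon$-loss, and its exponent $p$ lies strictly above the critical value $1+s$. We do not treat projections onto lines or higher dimensions.

Section \ref{sPlanes} proves the positive results, assuming Lemma \ref{planks}. Section \ref{sExamples} contains the counterexamples, and the lemma is proved in Appendix \ref{app}.

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The closed ball with centre $x$ and radius $r$ is $B(x,r)$, and $\mu_\theta$ is the push-forward of $\mu$ under $\pi_\theta$. Throughout,
\[
\eta_j:=\big(\varphi(2^{-j})/\psi(2^{-j})\big)^{1/s},\qquad j\ge0.
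\]
This sequence is non-increasing, and (a) says that $\sum_j\eta_j<\infty$.

\section{Acknowledgements}

Several ideas below are borrowed. The frequency decomposition is of the kind used by Pramanik and Seeger \cite{PrS} and in \cite{G6}, and we sum the pieces by Bourgain's interpolation trick \cite{Bo}. The appendix quotes the refined decoupling theorem of \cite{G6}, which descends from \cite{BD,GIOW}, and the multilinear Kakeya inequality \cite{BCT,Gu}. Its two reductions follow Bourgain and Guth \cite{BG} and Tao, Vargas and Vega \cite{TVV}, and its two-scale argument is in the spirit of \cite{DGL}. Corollary \ref{packing} is modelled on a planar result of Peres, Simon and Solomyak \cite{PSS}. The counterexample adapts the slowly rotating constructions of Keich \cite{Ke} and of the appendix to \cite{BFVZ}. Related constructions appear in \cite{YZ,Ha3}.

\section{Projections onto planes}\label{sPlanes}

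\subsection{Coordinates}
Let $\cG$ be the class of $G\in C^2(\R)$ with $G(0)=G'(0)=0$ and $\frac12\le G''\le2$. Given $G\in\cG$, consider the model curve $\gamma(\theta)=(1,\theta,G(\theta))$, $\theta\in[0,1]$. Define linear functionals by
\[
x=\ell_2(x)\gamma(\theta)+\ell_1^\theta(x)\gamma'(\theta)+\ell_0^\theta(x)e_3.
\]
Explicitly, $\ell_2(x)=x_1$, $\ell_1^\theta(x)=x_2-\theta x_1$ and
\[
\ell_0^\theta(x)=x_3-G'(\theta)x_2+(\theta G'(\theta)-G(\theta))x_1.
\]
Consequently
\begin{equation}\label{change}
\ell_1^{\theta'}=\ell_1^\theta-(\theta'-\theta)\ell_2,\qquad
\ell_0^{\theta'}=\ell_0^\theta-(G'(\theta')-G'(\theta))\ell_1^\theta+\kappa\ell_2,
\end{equation}
where $\kappa=G(\theta)-G(\theta')-G'(\theta')(\theta-\theta')$ lies between $\frac14(\theta-\theta')^2$ and $(\theta-\theta')^2$.

The model is stable under zooming in. Given $\theta_0$ and $\sigma>0$, put
\begin{equation}\label{zoom}
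\begin{gathered}
Lx=(\sigma^2\ell_2(x),\sigma\ell_1^{\theta_0}(x),\ell_0^{\theta_0}(x)),\\
\tilde G(t)=\sigma^{-2}\big(G(\theta_0+\sigma t)-G(\theta_0)-\sigma tG'(\theta_0)\big).
\end{gathered}
\end{equation}
Then $\tilde G\in\cG$. For $\theta=\theta_0+\sigma t$, the functionals of $\tilde G$ satisfy
\begin{equation}\label{zoom2}
\tilde\ell_0^{\,t}\circ L=\ell_0^\theta,\qquad \tilde\ell_1^{\,t}\circ L=\sigma\ell_1^\theta,\qquad \tilde\ell_2\circ L=\sigma^2\ell_2.
\end{equation}

Every non-degenerate curve is locally a model curve. Indeed, use $\gamma,\gamma',\gamma''$ at a given parameter as a basis. After a $C^2$ change of parameter, the curve is parallel to $(1,t,G(t))$ near $t=0$, with $G(0)=G'(0)=0$ and $G''(0)=1$. Now apply \eqref{zoom} to a short interval around $0$, and extend the resulting function from $[0,1]$ to a member of $\cG$. Our gauges are doubling, so these changes, and uniformly invertible linear maps on the target planes, only affect constants. From now on we work with a model curve and with
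\[
\pi_\theta:=(\ell_0^\theta,\ell_1^\theta)\colon\R^3\to\R^2,\qquad\theta\in[0,1].
\]

Identifying functionals with frequencies, we have $\widehat{\mu_\theta}(\xi)=\hat\mu(\xi_0\ell_0^\theta+\xi_1\ell_1^\theta)$. The map $(\theta,\xi)\mapsto\zeta=\xi_0\ell_0^\theta+\xi_1\ell_1^\theta$ has Jacobian $|\xi_1|$. It is at most two-to-one for $\xi\ne0$, because $\zeta(\gamma(\theta))=0$ has at most two solutions $\theta$. Thus
\begin{equation}\label{jac}
\int_0^1\int_{\R^2}|v(\xi_0\ell_0^\theta+\xi_1\ell_1^\theta)|^2|\xi_1|\,d\xi\,d\theta\le2\|v\|_{L^2(\R^3)}^2.
\end{equation}

\subsection{Planks and frequency pieces}
Let $R=1/h=2^l$ with $l\ge0$, and write
\[
\|x\|_\theta:=\max\{|\ell_0^\theta(x)|,\,h|\ell_1^\theta(x)|,\,h^2|\ell_2(x)|\}.
\]
A \emph{plank} is a set $T=\{x:\|x-z_T\|_{\theta_T}\le1\}$ with $\theta_T\in h\Z\cap[0,1)$. It has dimensions about $1\times R\times R^2$. A family of planks is \emph{separated} if distinct members with the same parameter $\theta$ have centres at $\|\cdot\|_\theta$-distance at least $1$. A \emph{wave packet} for $T$ is a function $W_T$ with
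\[
|W_T(x)|\le C_N(1+\|x-z_T\|_{\theta_T})^{-N}\quad\text{for all }N,
\]
whose Fourier transform is supported in
\[
\{\xi_0\ell_0^{\theta_T}+\xi_1\ell_1^{\theta_T}+\xi_2\ell_2:\ \tfrac14\le|\xi_0|\le4,\ |\xi_1|\le20h,\ |\xi_2|\le20h^2\}.
\]
Here $(C_N)$ is a fixed sequence. Assume that
\begin{equation}\label{frost}
\mu(B(x,r))\le r^s,\qquad x\in\R^3,\ 1\le r\le R^2.
\end{equation}
A plank is covered by $\lesssim R$ balls of radius $R$. Summing over translates of $T$ gives
\begin{equation}\label{plankmass}
\int(1+\|x-z_T\|_{\theta_T})^{-4}\,d\mu(x)\lesssim R^{1+s}.
\end{equation}

\begin{lemma}[Planks lemma]\label{planks}
For every $1<s\le2$ there is $p>1+s$ with the following property. If $\mu$ satisfies \eqref{frost}, $\T$ is a finite separated family of planks, and $W_T$ are wave packets, then
\[
\int\Big|\sum_{T\in\T}W_T\Big|^p\,d\mu\lesssim R^{1+s}\,\#\T.
\]
The constant depends only on $s$ and $(C_N)$.
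\end{lemma}

The proof is in Appendix \ref{app}. To apply the lemma, fix an even smooth function $0\le\beta\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\alpha(t)=\beta(t)-\beta(2t)$. For $j\in\Z$, let $\Delta_{j,l}$ be the Fourier multiplier on $\R^2$ with symbol
\[
\beta(2^{-j}\xi_0)\alpha(2^{-j}\xi_1)\quad\text{if }l=0,\qquad
\alpha(2^{-j}\xi_0)\alpha(2^{l-j}\xi_1)\quad\text{if }l\ge1.
\]
These symbols sum to $1$ almost everywhere. Those with $j\ge1$ sum to $1-\beta(\xi_0)\beta(\xi_1)$. The kernels are uniformly bounded in $L^1$.

\begin{proposition}\label{piece}
For every $1<s\le2$ there is $q\in(1,1+1/s)$ with the following property. Let $\delta=2^{-j}$ and $h=2^{-l}$. If $\mu$ is a finite measure with $\mu(B(x,r))\le Kr^s$ for $\delta\le r\le\delta/h^2$, then
\[
\int_0^1\|\Delta_{j,l}\mu_\theta\|_t^t\,d\theta\lesssim(K\delta^{s-2})^{t-1}h^{1-s(t-1)}\mu(\R^3),\qquad t\in\{q,2\}.
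\]
\end{proposition}

\begin{proof}
By scaling, we may take $\delta=K=1$. Let $p$ be as in Lemma \ref{planks}. Its conjugate exponent satisfies $p'<1+1/s$, and we fix $q\in(p',1+1/s)$.

For an interval $I\subset[0,1]$ of length $h$ and a function $u$ on $\R^3$,
\begin{equation}\label{riesz}
\int_I\|\Delta_{0,l}u_\theta\|_t^t\,d\theta\lesssim h^{3-2t}\|u\|_t^t,\qquad1\le t\le2.
\end{equation}
This is clear for $t=1$. For $t=2$ it follows from \eqref{jac}, since $|\xi_1|\sim h$ on the support of the symbol. The other cases follow by interpolation.

If $l=0$, apply \eqref{riesz} to $u=\mu*\check\chi$, where $\chi$ is a bump function equal to $1$ on a large ball. Since $\|u\|_\infty\lesssim1$ and $\|u\|_1\lesssim\mu(\R^3)$, the claim follows.

Let $l\ge1$. Fix an even bump function $\chi$ which equals $1$ on $\{\frac12\le|\xi_0|\le2,\ |\xi_1|,|\xi_2|\le10\}$ and is supported in $\{\frac14\le|\xi_0|\le4,\ |\xi_1|,|\xi_2|\le20\}$. For $\vartheta\in h\Z\cap[0,1)$, put
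\[
\chi_\vartheta(\xi_0\ell_0^\vartheta+\xi_1\ell_1^\vartheta+\xi_2\ell_2)=\chi(\xi_0,R\xi_1,R^2\xi_2),\qquad u^\vartheta=\mu*\check\chi_\vartheta.
\]
By \eqref{change}, $\Delta_{0,l}\mu_\theta=\Delta_{0,l}(u^\vartheta)_\theta$ for $\theta\in[\vartheta,\vartheta+h]$.

Tile $\R^3$ by translates of $\{\|x\|_\vartheta\le\frac12\}$, which has volume $R^3$. The planks $T$ with the same centres and parameter $\vartheta$ are separated. In each tile, choose a point $x_T$ maximising $|u^\vartheta|$. Then $W_T(x)=R^3\check\chi_\vartheta(x_T-x)$ is a wave packet, and $a_T:=\int W_T\,d\mu=R^3u^\vartheta(x_T)$. Summing \eqref{riesz} over $\vartheta$ gives
\begin{equation}\label{sampled}
\int_0^1\|\Delta_{0,l}\mu_\theta\|_t^t\,d\theta\lesssim h^{3-2t}R^{3-3t}\sum_T|a_T|^t=h^t\sum_T|a_T|^t.
\end{equation}

Suppose that $n$ of these planks have $|a_T|>\lambda$. Multiply their wave packets by unimodular constants so that $a_T>0$. H\"older's inequality and Lemma \ref{planks} give $\lambda n\lesssim(R^{1+s}n)^{1/p}\mu(\R^3)^{1/p'}$, that is,
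\[
n\lesssim\lambda^{-p'}R^{(1+s)(p'-1)}\mu(\R^3).
\]
Also $|a_T|\lesssim R^{1+s}$ by \eqref{plankmass}. Since $t>p'$, summing over dyadic $\lambda$ yields $\sum_T|a_T|^t\lesssim R^{(1+s)(t-1)}\mu(\R^3)$. Insert this in \eqref{sampled}.
\end{proof}

The exponent of $h$ in Proposition \ref{piece} is negative for $t=2$ and positive for $t=q$. Both theorems follow by playing these two estimates against each other.

\subsection{A single scale}

\begin{proof}[Proof of Theorem \ref{main2}]
The sharpness is shown in Section \ref{sExamples}. For the estimate, assume that $\delta=1$. Choose a Schwartz function $\omega\ge0$ on $\R^2$ with $\omega\ge1$ on $B(0,2)$ and $\hat\omega$ supported in the open unit disc. Write
\[
u(\theta,y):=\omega*\mu_\theta(y)=\sum_{l\ge0}u_l(\theta,y),\qquad u_l:=\sum_{j\le0}\omega*\Delta_{j,l}\mu_\theta.
\]
Since $s<2$, the bounds in Proposition \ref{piece} can be summed over $j\le0$. With norms taken on $[0,1]\times\R^2$,
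\[
\|u_l\|_t^t\lesssim2^{-l(1-s(t-1))}\mu(\R^3),\qquad t\in\{q,2\}.
\]
Let $u'$ be the sum of the $u_l$ with $2^{-l}\ge\lambda^{-1/s}$, and let $u''=u-u'$. Summing two geometric series,
\[
\|u'\|_2^2\lesssim\lambda^{1-1/s}\mu(\R^3),\qquad\|u''\|_q^q\lesssim\lambda^{q-1-1/s}\mu(\R^3).
\]
Where $u>\lambda$, one of $|u'|,|u''|$ is at least $u/2$. Hence
\[
\iint_{\{u>\lambda\}}u\lesssim\lambda^{-1}\|u'\|_2^2+\lambda^{1-q}\|u''\|_q^q\lesssim\lambda^{-1/s}\mu(\R^3).
\]
Finally, $u(\theta,\cdot)\ge\mu_\theta(B(y,1))$ on $B(y,1)$. Cover $\{y:\mu_\theta(B(y,1))>\lambda\}$ by boundedly overlapping unit discs centred in this set. This shows that its $\mu_\theta$-measure is $\lesssim\int_{\{u(\theta,\cdot)>\lambda\}}u(\theta,y)\,dy$. Integrate in $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packing}]
Frostman's lemma gives a non-zero measure $\mu$ on a compact subset of $B$ with $\mu(B(x,r))\le r^s$ for all $r>0$. Put $s'=\max\{s,3/2\}$, and apply Theorem \ref{main2} with exponent $s'$ to $\delta^{s'-s}\mu$. We find that the pairs $(x,\theta)$ with $\mu_\theta(B(\pi_\theta x,\delta))>\lambda\delta^s$ have measure $\lesssim\lambda^{-1/s'}\mu(\R^3)$, uniformly in $\delta$. By Fatou's lemma, for almost every $\theta$,
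\[
\liminf_{\delta\to0}\delta^{-s}\mu_\theta(B(y,\delta))<\infty\quad\text{for }\mu_\theta\text{-a.e. }y.
\]
The density theorem for packing measure \cite[Chapter 6]{Mat} now shows that the support of $\mu_\theta$ has positive $s$-dimensional packing measure.
\end{proof}

\subsection{All scales}
We need a criterion for absolute continuity with respect to $\cH^\psi$. In the next lemma, $(\Delta_\iota)$ is the family $(\Delta_{j,l})_{j\ge1,l\ge0}$ if $d=2$, and the family of multipliers with symbols $\alpha(2^{-j}\xi)$, $j\ge1$, if $d=1$. We write $j(\iota)$ for the index $j$ of $\Delta_\iota$.

\begin{lemma}\label{ac}
Let $d\in\{1,2\}$ and $1<q\le2$. Let $\psi$ be a gauge with $\psi(r)/r^d$ non-increasing, and put $\lambda_j=2^{jd}\psi(2^{-j})$. Let $\nu$ be a finite measure on $\R^d$. If there are exponents $t_\iota\in\{q,2\}$ with
\[
\sum_\iota\lambda_{j(\iota)}^{1-t_\iota}\|\Delta_\iota\nu\|_{t_\iota}^{t_\iota}<\infty,
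\]
then $\nu\ll\cH^\psi$.
\end{lemma}

\begin{proof}
Note that $\lambda_j\le\lambda_{j+1}\le2^d\lambda_j$. For any subfamily of indices,
\[
\Big\|\sum\Delta_\iota\nu\Big\|_t^t\lesssim\sum\|\Delta_\iota\nu\|_t^t,\qquad1\le t\le2.
\]
Indeed, $\Delta_\iota=\tilde\Delta_\iota\Delta_\iota$ for slightly enlarged multipliers $\tilde\Delta_\iota$. The map $(f_\iota)\mapsto\sum\tilde\Delta_\iota f_\iota$ is bounded $\ell^1(L^1)\to L^1$, and also $\ell^2(L^2)\to L^2$ by bounded overlap of the symbols. Interpolate.

Group the indices according to the integer $k$ with $2^k\le\lambda_{j(\iota)}<2^{k+1}$. Let $j_k$ be the least $j$ in the $k$th non-empty group. Let $f_{k,t}$ be the sum of the $\Delta_\iota\nu$ in that group with $t_\iota=t$. Then $\sum_{k,t}2^{k(1-t)}\|f_{k,t}\|_t^t<\infty$. Truncating at height $2^k$, we obtain
\[
\sum_tf_{k,t}=g_k+v_k,\qquad|g_k|\lesssim2^k,\qquad\sum_k\|v_k\|_1<\infty.
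\]
Let $P_k$ have symbol $1-\prod_i\beta(2^{2-j_k}\xi_i)$. Then $P_k$ fixes $g_k+v_k$, and it is uniformly bounded on $L^1$. In the sense of distributions,
\[
\nu=f+\sum_kP_kg_k+v,
\]
where the low frequency part $f$ is bounded and $v=\sum_kP_kv_k\in L^1$.

Let $\omega\in C_c^\infty(\R^d)$ be radially non-increasing, with $\omega=1$ on the unit ball. For $r=2^{-m}$ and $y\in\R^d$, put $\omega_r=\omega((\cdot-y)/r)$. Then $\|P_k\omega_r\|_1\lesssim r^d\min\{1,2^{3(m-j_k)}\}$. The groups with $j_k\le m$ satisfy $\sum2^k\lesssim\lambda_m$. The others satisfy $2^k\le2^{d(j_k-m)}\lambda_m$, and the $j_k$ are distinct. Therefore
\begin{equation}\label{test}
\int\omega_r\,d\nu\lesssim r^d\lambda_m+\int\omega_r|v|=\psi(r)+\int\omega_r|v|.
\end{equation}

Let $E$ be a Borel set with $\cH^\psi(E)=0$. Then $E$ is Lebesgue null. By the differentiation theorem for measures, $\int_{B(y,r)}|v|=o(\nu(B(y,r)))$ for $\nu$-almost every $y\in E$. Since $\omega$ is a superposition of indicators of balls, the last term in \eqref{test} can be absorbed at these points for small $r$. Thus $\limsup_{r\to0}\nu(B(y,r))/\psi(r)<\infty$ for $\nu$-almost every $y\in E$, and this forces $\nu(E)=0$.
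\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, \emph{(a)} $\Rightarrow$ \emph{(b)}]
Multiplying $\varphi$ by a constant, assume that $\eta_0\le1$. Frostman's lemma for general gauges \cite[Chapter II]{Ca} gives a non-zero measure $\mu$ on a compact subset of $B$ with $\mu(B(x,r))\le\varphi(r)$ for $0<r\le1$. We may assume that its support has diameter at most $1$. It suffices to show that $\mu_\theta\ll\cH^\psi$ for almost every $\theta$.

\emph{The case $1<s\le2$.} Given $j\ge1$ and $l\ge0$, put $i=\max\{j-2l,0\}$ and $h=2^{-l}$. Since $\varphi(r)/r^s$ is non-decreasing and $\mu(\R^3)\le\varphi(1)$, Proposition \ref{piece} applies with $K=2^{is}\varphi(2^{-i})$. Since $\psi(r)/r^s$ is non-increasing, $K2^{-js}/\psi(2^{-j})\le\eta_i^s$. With $\lambda_j=4^j\psi(2^{-j})$, we obtain
\[
\lambda_j^{1-t}\int_0^1\|\Delta_{j,l}\mu_\theta\|_t^t\,d\theta\lesssim h\Big(\frac{\eta_i}{h}\Big)^{s(t-1)}\mu(\R^3).
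\]
Choose $t=2$ if $h\ge\eta_i$, and $t=q$ otherwise. The right hand side is then
\[
\lesssim\eta_i\min\{\eta_i/h,\,h/\eta_i\}^c,\qquad c=\min\{s-1,\,1-s(q-1)\}>0.
\]
For fixed $i\ge1$, the index $j$ is determined by $l$, and the sum over $l$ is $\lesssim\eta_i$. For $i=0$, each $l$ comes with at most $2l$ values of $j$, and the sum is finite. By (a), the total is finite. Hence Lemma \ref{ac} applies to $\mu_\theta$ for almost every $\theta$.

\emph{The case $s=1$.} For $a\in[0,1]$, let $\nu_{\theta,a}$ be the push-forward of $\mu$ under $\ell_1^\theta+a\ell_0^\theta$. The substitution $\xi=(a\tau,\tau)$ in \eqref{jac} gives
\begin{align*}
\int_0^1\!\!\int_0^1\!\int_{|\tau|\sim2^j}|\hat\nu_{\theta,a}(\tau)|^2\,d\tau\,da\,d\theta
&\lesssim4^{-j}\int_{|\zeta|\lesssim2^j}|\hat\mu(\zeta)|^2\,d\zeta\\
&\lesssim2^j\varphi(2^{-j})\mu(\R^3).
\end{align*}
After division by $\lambda_j=2^j\psi(2^{-j})$, the right hand side becomes $\eta_j\mu(\R^3)$. By Lemma \ref{ac} with $d=1$, we have $\nu_{\theta,a}\ll\cH^\psi$ for almost every $(\theta,a)$. Since $\nu_{\theta,a}$ is a Lipschitz image of $\mu_\theta$, also $\mu_\theta\ll\cH^\psi$ for almost every $\theta$.

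\emph{The case $s<1$.} We truncate Kaufman's argument. If $|\pi_\theta z|\le\delta$ and $|z|$ is much larger than $\delta$, then $|z_1|\sim|z|$ and $|z_2-\theta z_1|\le\delta$. So
\begin{equation}\label{sublevel}
|\{\theta\in[0,1]:|\pi_\theta z|\le\delta\}|\lesssim\delta/|z|.
\end{equation}
Fix $x$ in the support of $\mu$. Let $A_i=B(x,2^{-i})\setminus B(x,2^{-i-1})$ and $\rho_i=2^{-i}\eta_i$. For $i\le j$,
\begin{equation}\label{annulus}
\mu(A_i)\le\varphi(2^{-i})\le(2^j\rho_i)^s\psi(2^{-j}).
\end{equation}
The ball $B(x,2^{-j})$ has mass at most $\psi(2^{-j})$. Since $\rho_{i+1}\le\rho_i/2$, the annuli with $i<j$ and $\rho_i\le2^{-j}$ have total mass $\lesssim\psi(2^{-j})$. Thus $\mu_\theta(B(\pi_\theta x,2^{-j}))\lesssim\psi(2^{-j})+N_j(\theta)$, where
\[
N_j(\theta)=\sum_{i:\,\rho_i>2^{-j}}\mu(\{y\in A_i:|\pi_\theta(x-y)|\le2^{-j}\}).
\]
By \eqref{sublevel} and \eqref{annulus},
\[
\sum_j\int_0^1\frac{N_j(\theta)}{\psi(2^{-j})}\,d\theta\lesssim\sum_i\sum_{j:\,2^{-j}<\rho_i}(2^j\rho_i)^s2^{i-j}\lesssim\sum_i2^i\rho_i=\sum_i\eta_i<\infty.
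\]
By Fubini's theorem, for almost every $\theta$ the upper $\psi$-density of $\mu_\theta$ is finite $\mu_\theta$-almost everywhere. Hence $\mu_\theta\ll\cH^\psi$.
\end{proof}

\section{Counterexamples}\label{sExamples}

We keep the coordinates of Section \ref{sPlanes}, in which
\begin{equation}\label{images}
\pi_\theta\gamma(\vartheta)=\big(O(|\vartheta-\theta|^2),\,\vartheta-\theta\big),\qquad\pi_\theta\gamma'(\vartheta)=\big(O(|\vartheta-\theta|),\,1\big).
\end{equation}

\begin{proof}[Sharpness in Theorem \ref{main2}]
Let $\delta=1$, and let $R$ be large. On the rectangle $\{a\gamma(0)+b\gamma'(0):0\le a\le R^2,\ 0\le b\le R\}$, take the product of Lebesgue measure in $a$ and an $(s-1)$-dimensional Frostman measure of mass $\sim R^{s-1}$ in $b$. A constant multiple $\mu$ of this product satisfies the hypothesis, and $\mu(\R^3)\sim R^{1+s}$. For $0\le\theta\le1/R$, the measure $\mu_\theta$ lives on an $O(1)\times O(R)$ rectangle, by \eqref{images}. So half of its mass lies in squares of diameter $1$ which have mass $\gtrsim R^s$. For a suitable $\lambda\sim R^s$, the integral in the theorem is therefore $\gtrsim\lambda^{-1/s}\mu(\R^3)$.
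\end{proof}

The next construction reproduces this picture at every scale, with a slowly turning rectangle.

\begin{proof}[Proof of Theorem \ref{main} when \emph{(a)} fails]
Assume that $\sum_j\eta_j=\infty$. Put $\epsilon_j=(\eta_0+\dots+\eta_j)^{-1}$. Then $\epsilon_j$ and $\epsilon_j\eta_j$ decrease to $0$, and $\sum_j\epsilon_j\eta_j=\infty$. Let
\[
l_j=\lceil\log_2(1/(\epsilon_j\eta_j))\rceil,\qquad\Lambda_l=\{j\ge1:l_j=l\}.
\]
Each $\Lambda_l$ is a finite interval of integers, on which $\eta_j$ varies by a factor of at most $2$. By monotonicity,
\begin{equation}\label{flat}
2^{js}\varphi(2^{-j})\text{ and }2^{js}\psi(2^{-j})\text{ vary by a factor of at most $2^s$ on }\Lambda_l.
\end{equation}
Call $j$ \emph{good} if all integers in $[j-l_j,j+l_j]$ belong to $\Lambda_{l_j}$. At most $2l$ elements of $\Lambda_l$ are not good, so $\sum_{j\text{ good}}2^{-l_j}=\infty$. Define
\[
\theta_j=\dist\Big(\sum_{i\le j,\ i\text{ good}}2^{-l_i},\,2\Z\Big)\in[0,1].
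\]
This sequence sweeps $[0,1]$ infinitely often. Hence, for every $\theta\in[0,1]$, there are infinitely many good $j$ such that
\begin{equation}\label{sweep}
|\theta_i-\theta|\le2^{-l_j}(1+i-j)\quad\text{for all }i\ge j.
\end{equation}
Put $\vartheta_i=\theta_{i+l_i}$ if $s>1$, and $\vartheta_i=\theta_i$ if $s\le1$.

Let $N_j=\lfloor\log_2(\varphi(1)/\varphi(2^{-j}))\rfloor$ and $n_j=N_j-N_{j-1}$. By admissibility, $\lfloor s\rfloor\le n_j\le3$. Let $B$ be the compact set of all sums
\[
\sum_{i\ge1}2^{-i}\big(d_{i,1}\gamma(\vartheta_i)+d_{i,2}\gamma'(\theta_i)+d_{i,3}e_3\big),
\]
where $d_{i,k}\in\{0,1\}$, and $d_{i,k}=0$ for $k>n_i$. Let $\mu$ be the distribution of the sum when the free digits are independent and fair.

The vectors $\gamma,\gamma',e_3$ form a triangular matrix with unit diagonal. Suppose that the sum is known up to an error $2^{-j}$. Its first coordinate leaves $O(1)$ choices for $(d_{i,1})_{i\le j}$. Given these digits, the second coordinate leaves $O(1)$ choices for $(d_{i,2})_{i\le j}$, and likewise for the third. Thus $\mu(B(x,2^{-j}))\lesssim2^{-N_j}\sim\varphi(2^{-j})$, and $\cH^\varphi(B)>0$.

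Fix $\theta\in[0,1]$ and a good $j$ satisfying \eqref{sweep}. Write $l=l_j$, $h=2^{-l}$ and $\rho=2^{-j}$. We claim that $\pi_\theta(B)$ is covered by $\lesssim2^{N_j}$ discs of radius $\rho h$.

First, only $O_s(1)$ indices $i\in(j,j+l]$ have $n_i>\lceil s\rceil$. Indeed, the numbers $x_i=\log_2(\varphi(2^{1-i})/\varphi(2^{-i}))$ satisfy $x_i\ge s$, and \eqref{flat} gives $\sum_{j<i\le j+l}(x_i-s)\le s$. If $s$ is an integer, then $n_i\ge s$ and $\sum_{j<i\le j+l}(n_i-s)\le s+1$. Otherwise, $n_i>\lceil s\rceil$ forces $x_i-s>\lceil s\rceil-s>0$. Note also that the digits with $i>j+l$ contribute only $O(\rho h)$ to the sum.

Suppose that $s>1$. Fix $d_{i,1}$ for $i\le j-l$, fix $d_{i,2}$ for $i\le j$, and fix $d_{i,3}$ for $i\le j+l$. Since every $n_i\ge1$, there are $\lesssim2^{N_j-l}$ ways to do this. By \eqref{images} and \eqref{sweep}, the remaining first digits with $i\le j+l$ move the two coordinates of the projection by at most a constant times
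\[
\sum_{u\ge1}2^{l-j-u}(h^2u^2,\,hu)\lesssim(\rho h,\,\rho),\qquad u=i+l-j.
\]
The remaining second digits move them by at most a constant times $\sum_{u\ge1}2^{-j-u}(hu,1)\lesssim(\rho h,\rho)$. So each choice leaves an $O(\rho h)\times O(\rho)$ rectangle. This is covered by $\lesssim2^l$ discs of radius $\rho h$, as claimed.

Suppose that $s\le1$. Fix all digits with $i\le j$, and also $d_{i,2},d_{i,3}$ for $i\le j+l$. There are $\lesssim2^{N_j}$ ways to do this. The remaining first digits move the projection by $\lesssim\sum_{u\ge1}2^{-j-u}hu\lesssim\rho h$, and the claim follows again.

By \eqref{flat}, the $\psi$-sum of this cover is
\[
\lesssim\frac{\psi(\rho h)}{\varphi(\rho)}\lesssim\frac{h^s\psi(\rho)}{\varphi(\rho)}=\Big(\frac h{\eta_j}\Big)^s\le\epsilon_j^s.
\]
Letting $j\to\infty$ gives $\cH^\psi(\pi_\theta(B))=0$ for every $\theta\in[0,1]$.
\end{proof}

\appendix

\section{Proof of the planks lemma}\label{app}

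Recall the setting: $1<s\le2$, $G\in\cG$, $R=1/h=2^l$, the measure $\mu$ satisfies \eqref{frost}, and $\T$ is a finite separated family of planks. Write $F=\sum_{T\in\T}W_T$. For $I\subset\R$, let $\T_I=\{T\in\T:\theta_T\in I\}$, and let $F_I$ be the corresponding sum. The goal is
\[
\int|F|^p\,d\mu\lesssim R^{1+s}\#\T\quad\text{for some }p>1+s.
\]

\subsection{Overview of the proof}
We first prove the estimate with a loss $R^\epsilon$, for some $p_0>1+s$. By induction on scales, it is enough to consider points where three separated intervals of directions contribute. There, refined decoupling bounds $|F|$ in terms of the number $M$ of planks through a point. A geometric argument on the scales $R$ and $R^2$ shows that $M$ is rarely large. Next, two separated intervals of directions gain a power of $R$ in $L^1(\mu)$, and hence in $L^p(\mu)$ for every $p<p_0$. This gain can be summed over all angular scales, which removes the loss.

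Two known results are used. The first is the multilinear Kakeya inequality \cite{BCT,Gu}.

\begin{thm}\label{kakeya}
Let $\mathcal T_1,\mathcal T_2,\mathcal T_3$ be finite families of tubes of radius $r$ in $\R^3$. Assume that the unit directions of any three tubes, one from each family, have determinant at least $c>0$ in absolute value. Then
\[
\int\prod_{i=1}^3\Big(\sum_{U\in\mathcal T_i}\mathbf 1_U\Big)^{1/2}\lesssim_cr^3\prod_{i=1}^3(\#\mathcal T_i)^{1/2}.
\]
\end{thm}

The second is refined decoupling for cones over $C^2$ curves, \cite[Theorem 9]{G6}; see also \cite[Theorem A.1]{Ha2}. In our notation it reads as follows. Dilates of planks are taken about their centres.

\begin{thm}\label{refined}
Let $b>0$ and $M\ge1$. Let $Y$ be a union of lattice unit cubes in a ball of radius $10R^2$, each of which meets at most $M$ of the sets $R^bT$, $T\in\T$. Then, uniformly for $G\in\cG$,
\[
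\int_Y|F|^6\,dx\lesssim_bR^{Cb}M^2R^3\,\#\T.
\]
\end{thm}

To match the formulation in \cite{G6}, take the exponent there to be $6$ and the scale to be comparable to $R^2$. Then sort the wave packets by the dyadic size of $\|W_T\|_6^6\lesssim R^3$, discarding negligible ones. The cone is generated by
\begin{equation}\label{legendre}
\ell_0^\theta=(G^*(u),-u,1),\qquad u=G'(\theta),
\end{equation}
where the Legendre transform $G^*$ belongs to $\cG$. The constant in \cite{G6} depends on the generating curve only through its $C^2$ norm and a lower bound for its determinant, so it is uniform over $\cG$.

\subsection{The details}
Put $w(x)=\sum_{T\in\T}(1+\|x-z_T\|_{\theta_T})^{-4}$. By separation, the terms with a given parameter have a bounded sum. Together with \eqref{plankmass}, this gives
\begin{equation}\label{trivial}
|F_I|\lesssim w\lesssim R,\qquad\int w\,d\mu\lesssim R^{1+s}\#\T,\qquad\sum_\theta\int|F_{\{\theta\}}|^p\,d\mu\lesssim_pR^{1+s}\#\T
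\end{equation}
for $p\ge1$. In particular, all estimates below are trivial for bounded $R$.

\emph{Rescaling.} Let $\sigma\in[h,1]$ be a dyadic number, let $\theta_0\in h\Z\cap[0,1)$, and put $I=[\theta_0,\theta_0+\sigma)$. By \eqref{zoom2}, the map $L$ of \eqref{zoom} takes $\T_I$ to a separated family of planks for $\tilde G$, with $\sigma R$ in place of $R$. It takes wave packets to wave packets with the same constants. The preimage of a ball of radius $r$ is covered by $\lesssim1/\sigma$ balls of radius $r/\sigma$. So a constant multiple of $\sigma^{1+s}L_\sharp\mu$ satisfies \eqref{frost} at the new scale. Since $\sigma^{-1-s}(\sigma R)^{1+s}=R^{1+s}$, any bound of the form $Q(R)R^{1+s}\#\T$ for the integrals below yields the bound $CQ(\sigma R)R^{1+s}\#\T_I$ for planks with parameters in $I$. Here $C$ depends only on $s$.

\emph{Localisation.} Fix a small $b>0$. We write $A\lessapprox A'$ if $A\lesssim R^{Cb}A'$, where $C$ is absolute and the implicit constant may depend on $b$ and on the parameter $K$ below. Let $T^*=R^{2b}T$ and $M_I=\sum_{T\in\T_I}\mathbf 1_{T^*}$. Then
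\begin{equation}\label{tails}
|F_I|\lesssim_bM_I+R^{-200}w,\qquad M_I\lessapprox w.
\end{equation}
Tile $\R^3$ by cubes $Q_0$ of side $R^2$. Let $n(Q_0)$ be the number of $T\in\T$ for which $T^*$ meets $Q_0$. Then
\begin{equation}\label{local}
\mu(Q_0)\lesssim R^{2s},\qquad\sum_{Q_0}n(Q_0)\lessapprox\#\T.
\end{equation}

\begin{proposition}\label{three}
There is $p_0\in(1+s,6)$ with the following property. If $I_1,I_2,I_3$ are intervals at mutual distances at least $1/K$, then for every $\epsilon>0$,
\[
\int\min_i|F_{I_i}|^{p_0}\,d\mu\lesssim_{K,\epsilon}R^\epsilon R^{1+s}\#\T.
\]
\end{proposition}

\begin{proof}
The set where $\min_i|F_{I_i}|\le1$ is handled by \eqref{trivial}. Fix $Q_0$, and write $n=n(Q_0)$ and $M_i=M_{I_i}$. The rest of $Q_0$ splits into $\lessapprox1$ sets $Y$ on which
\[
\min_i|F_{I_i}|\sim A\ge1,\qquad M\le\min_iM_i<2M,
\]
and on which $\min_iM_i$ is attained by a fixed index $i_0$. By \eqref{tails},
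\begin{equation}\label{first}
A\lessapprox M,\qquad1\le M\lessapprox R.
\end{equation}
Assume that $m:=\mu(Y)>0$, and put $X=R^{1+s}n/m$. By \eqref{local}, it suffices to prove $A^{p_0}\lessapprox X$ and then take $b$ small.

\emph{Step 1: decoupling.} We claim that
\begin{equation}\label{second}
A^6\lessapprox M^2R^{2-s}X.
\end{equation}
Let $F'$ be the sum of the $W_T$ with $T\in\T_{I_{i_0}}$ and $T^*\cap Q_0\ne\emptyset$. For large $R$, we have $|F'|\gtrsim A$ on $Y$. Since $F'$ has bounded frequency support and $|F'|\lesssim R$,
\[
A^6\lesssim\int_{B(x,R^b)}|F'|^6,\qquad x\in Y.
\]
Let $Y'$ be the union of the lattice unit cubes which meet one of these balls. If a cube meets both $B(x,R^b)$ and $R^bT$, then $x\in T^*$ for large $R$. So each cube of $Y'$ meets at most $2M$ of the sets $R^bT$ occurring in $F'$. Integrate the last display against $\mu|_Y$, and use \eqref{frost} and Theorem \ref{refined}. This gives
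\[
A^6m\lessapprox\int_{Y'}|F'|^6\lessapprox M^2R^3n,
\]
which is \eqref{second}.

\emph{Step 2: cubes of side $R$.} Split $Q_0$ into cubes $Q$ of side $R$. Let $m_Q=\mu(Y\cap Q)$, let $n_{i,Q}$ be the number of $T\in\T_{I_i}$ with $T^*\cap Q\ne\emptyset$, and let $\Pi_Q=n_{1,Q}n_{2,Q}n_{3,Q}$.

By \eqref{legendre}, three functionals $\ell_0^{\theta_i}$ with $\theta_i\in I_i$ have determinant $\gtrsim_K1$ in absolute value. So three sets $T^*$, one from each family, meet in a set of diameter $\lessapprox1$. Hence
\begin{equation}\label{LW}
M^3m_Q\le\int_QM_1M_2M_3\,d\mu\lessapprox\Pi_Q.
\end{equation}
We also claim that, for each $i$,
\begin{equation}\label{L2}
M^2m_Q\le\int_QM_i^2\,d\mu\lessapprox R^2n_{i,Q}.
\end{equation}
Let $\omega\ge\mathbf 1_{[-1,1]}$ be a Schwartz function with $\hat\omega$ supported in $[-1,1]$, and let $c$ be the centre of $Q$. For each of the $n_{i,Q}$ planks in question, put
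\[
u_T(x)=\omega\big(R^{-2b}\ell_0^{\theta_T}(x-z_T)\big)\prod_{k=1}^3\omega\Big(\frac{x_k-c_k}{R}\Big).
\]
Then $u_T\ge\mathbf 1_{T^*\cap Q}$ and $\|u_T\|_1\lessapprox R^2$. Let $u_\theta$ be the sum of the $u_T$ with $\theta_T=\theta$. The centres of these planks satisfy $|\ell_1^\theta(z_T-c)|\lessapprox R$ and $|\ell_2(z_T-c)|\lessapprox R^2$. By separation, any unit interval contains $\lessapprox1$ of the numbers $\ell_0^\theta(z_T)$. Therefore $u_\theta\lessapprox1$, and
\[
\sum_\theta\|u_\theta\|_2^2\lessapprox R^2n_{i,Q}.
\]

The support of $\hat u_\theta$ lies within $O(1/R)$ of the segment $\{\tau\ell_0^\theta:|\tau|\le1\}$. Decompose $\sum_\theta u_\theta$ smoothly into pieces $u^\rho$, for dyadic $\rho\in[1/R,1]$. Here $u^\rho$ has frequencies of size $\sim\rho$, except that $u^{1/R}$ has frequencies of size $\lesssim1/R$. Each frequency of $u^\rho$ belongs to $\lesssim1/\rho$ of the supports. By Plancherel's theorem, $\|u^\rho\|_2^2\lessapprox\rho^{-1}R^2n_{i,Q}$. Balls of radius $1/\rho$ have $\mu$-mass at most $\rho^{-s}$, so
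\[
\int|u^\rho|^2\,d\mu\lesssim\rho^{3-s}\|u^\rho\|_2^2\lessapprox\rho^{2-s}R^2n_{i,Q}.
\]
Since $s\le2$, summing over $\rho$ proves \eqref{L2}.

Multiply \eqref{LW} by the three inequalities \eqref{L2}, and take fourth roots:
\begin{equation}\label{fine}
M^{9/4}m_Q\lessapprox R^{3/2}\Pi_Q^{1/2}.
\end{equation}

\emph{Step 3: the cube of side $R^2$.} The cubes $Q$ meeting $T^*$ lie in a tube of radius $\lessapprox R$ with direction $\gamma(\theta_T)$. Since $G''\ge\frac12$, Theorem \ref{kakeya} applies, and it gives $\sum_Q\Pi_Q^{1/2}\lessapprox n^{3/2}$. Summing \eqref{fine}, we get $M^{9/4}m\lessapprox R^{3/2}n^{3/2}$. As $m\lesssim R^{2s}$, it follows that
\[
M^{3/2}m\lessapprox Rn\,m^{1/3}\lesssim R^{1+2s/3}n.
\]
In other words,
\begin{equation}\label{third}
M^{3/2}R^{s/3}\lessapprox X.
\end{equation}

\emph{Step 4: the exponent.} We claim that some $p_0\in(1+s,6)$ satisfies
\begin{equation}\label{numer}
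\frac{3\tau}2+\frac s3\ge p_0\min\Big\{\tau,\frac{2\tau+2-s}{6-p_0}\Big\},\qquad0\le\tau\le1.
\end{equation}
By continuity, it is enough to check strict inequality with $1+s$ in place of $p_0$. The difference of the two sides is then piecewise linear in $\tau$, with one break point $(2-s)/(3-s)$. Its values at $0$, at the break point, and at $1$ are
\[
\frac s3,\qquad\frac{4s^2-9s+6}{6(3-s)},\qquad\frac{4s^2-17s+21}{6(5-s)}.
\]
Both quadratics have negative discriminant, so all three values are positive. This proves the claim.

Write $\min\{M,R\}=R^\tau$. By \eqref{first}, we may replace $M$ by $R^\tau$ in our estimates. If the minimum in \eqref{numer} is its first term, then \eqref{first} and \eqref{third} give $A^{p_0}\lessapprox R^{p_0\tau}\lessapprox X$. Otherwise \eqref{second}, \eqref{numer} and \eqref{third} give
\[
A^{p_0}\lessapprox\big(R^{2\tau+2-s}X\big)^{p_0/6}\le\big(R^{3\tau/2+s/3}\big)^{1-p_0/6}X^{p_0/6}\lessapprox X.\qedhere
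\]
\end{proof}

\begin{proposition}\label{lossy}
For every $\epsilon>0$, we have $\int|F|^{p_0}\,d\mu\lesssim_\epsilon R^\epsilon R^{1+s}\#\T$.
\end{proposition}

\begin{proof}
Let $Q(R)$ be the best constant in $\int|F|^{p_0}\,d\mu\le Q(R)R^{1+s}\#\T$, over all $G$, $\mu$, $\T$ and wave packets. It is finite by \eqref{trivial}. Let $K\in[8,R]$ be a dyadic number, and split $[0,1)$ into dyadic intervals of length $1/K$. Given $x$, choose $I_1$ with the largest $|F_I(x)|$. Then choose $I_2$ with the largest value outside $3I_1$, and $I_3$ with the largest value outside $3I_1\cup3I_2$. We have
\[
|F(x)|\le6|F_{I_1}(x)|+K\min_i|F_{I_i}(x)|.
\]
Raise this to the power $p_0$, and sum over the possible intervals. Rescaling and Proposition \ref{three} give
\[
Q(R)\le CQ(R/K)+C_{K,\epsilon}R^\epsilon,
\]
with $C$ independent of $K$. Choose $K$ so that $K^\epsilon\ge2C$, and iterate.
\end{proof}

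\begin{proposition}\label{two}
For $1\le p<p_0$, there is $c>0$ such that
\[
\int|F_IF_{I'}|^{p/2}\,d\mu\lesssim R^{-c}R^{1+s}\#\T
\]
whenever $I$ and $I'$ are intervals at distance at least $1/8$.
\end{proposition}

\begin{proof}
By H\"older's inequality and Proposition \ref{lossy}, it suffices to treat $p=1$. Let $T_1\in\T_I$ and $T_2\in\T_{I'}$ have parameters $\theta$ and $\theta'$. Any difference $y$ of two points in $T_1^*\cap T_2^*$ satisfies
\[
|\ell_0^\theta(y)|\lessapprox1,\qquad|\ell_0^{\theta'}(y)|\lessapprox1,\qquad|\ell_1^\theta(y)|\lessapprox R.
\]
Then \eqref{change} gives $|\ell_2(y)|\lessapprox R$. So $T_1^*\cap T_2^*$ has diameter $\lessapprox R$, and it lies in two transversal slabs of width $\lessapprox1$. It is therefore covered by $\lessapprox R$ unit balls, and $\mu(T_1^*\cap T_2^*)\lessapprox R$. By the Cauchy--Schwarz inequality,
\[
\int_{Q_0}(M_IM_{I'})^{1/2}\,d\mu\lessapprox\mu(Q_0)^{1/2}\big(R\,n(Q_0)^2\big)^{1/2}\lesssim R^{s+1/2}n(Q_0).
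\]
Sum over $Q_0$, using \eqref{trivial}, \eqref{tails} and \eqref{local}. For small $b$, this proves the case $p=1$ with $c=1/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{planks}]
Fix $p\in(1+s,p_0)$. Let $\cP_k$ be the set of pairs of dyadic intervals $I,I'\subset[0,1)$ of length $2^{-k}$ with $2^{-k}\le\dist(I,I')\le4\cdot2^{-k}$. We claim that, pointwise,
\begin{equation}\label{tree}
|F|\le3\max_\theta|F_{\{\theta\}}|+5\sum_{k=1}^l\max_{(I,I')\in\cP_k}|F_IF_{I'}|^{1/2}.
\end{equation}
Fix $x$, and start with $J_0=[0,1)$. Suppose that $J_{k-1}$ is a union of at most three consecutive dyadic intervals of length $2^{1-k}$. Among its at most six dyadic subintervals of length $2^{-k}$, choose $I$ with the largest $|F_I(x)|$, and put $J_k=J_{k-1}\cap3I$. Each of the at most five discarded intervals $I'$ satisfies $(I,I')\in\cP_k$ and $|F_{I'}(x)|\le|F_I(x)F_{I'}(x)|^{1/2}$. The final interval $J_l$ contains at most three parameters. This proves \eqref{tree}.

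The first term in \eqref{tree} is handled by \eqref{trivial}. A pair in $\cP_k$ lies in an interval of length $\sigma=\min\{1,2^{3-k}\}$, and after rescaling its members are at distance at least $1/8$. Proposition \ref{two} gives
\[
\int|F_IF_{I'}|^{p/2}\,d\mu\lesssim2^{-c(l-k)}R^{1+s}(\#\T_I+\#\T_{I'}).
\]
Each interval belongs to $O(1)$ pairs. By Minkowski's inequality,
\[
\|F\|_{L^p(\mu)}\lesssim\Big(1+\sum_{k=1}^l2^{-c(l-k)/p}\Big)\big(R^{1+s}\#\T\big)^{1/p}\lesssim\big(R^{1+s}\#\T\big)^{1/p}.\qedhere
\]
\end{proof}

\end{document}
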